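\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{rema}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\w}{\mathbf{w}}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{On the Cauchy problem for the elliptic-hyperbolic Ishimori system in the critical space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the elliptic-hyperbolic Ishimori system for maps from $\R^2$ to the sphere, with an arbitrary real coupling constant. We prove that it is globally well posed for $H^1$ data which are small in the scaling critical norm $\dot H^1(\R^2)$, and that the solutions scatter in a suitable frame. No weight is required. The proof pairs dyadic smoothing estimates with a substitute for the $L^1_xL^\infty_t$ maximal function norm, defined by integration along Lipschitz curves.
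\end{abstract}

\section{Introduction}

The subject of this paper is the initial value problem (IVP)
\begin{equation}\label{Ish}
\left\{\begin{array}{l}
\p_tS=S\times\Delta S+\kappa(\p_1\varphi\,\p_1S-\p_2\varphi\,\p_2S),\quad x\in\R^2,\ t\in\R,\\
\p_1\p_2\varphi=\omega:=S\cdot(\p_1S\times\p_2S),\\
S(0)=S_0,
\end{array}\right.
\end{equation}
where $S$ takes its values in the unit sphere $\Sp^2\subset\R^3$ and $\kappa\in\R$. The second equation is a wave equation in characteristic coordinates. It is supplemented with the radiation condition
\begin{equation}\label{rad}
\p_1\varphi=\int_{-\infty}^{x_2}\omega(t,x_1,y)\,dy,\qquad
\p_2\varphi=\int_{-\infty}^{x_1}\omega(t,y,x_2)\,dy.
\end{equation}
After a rotation by $\pi/4$, (\ref{Ish}) takes the more familiar form
$$
S_t=S\times(S_{XX}+S_{YY})+\kappa(\varphi_XS_Y+\varphi_YS_X),\quad
\varphi_{XX}-\varphi_{YY}=-2S\cdot(S_X\times S_Y).
$$

This is the elliptic-hyperbolic case of the spin model of Ishimori \cite{Ish}. It is integrable for $\kappa=1$, and for $\kappa=0$ it is the Schr\"odinger map equation. The scaling $S(\lambda^2t,\lambda x)$ preserves the equation and the norm $\|\nabla S\|_{L^2}$, so that $\dot H^1(\R^2)$ is the critical space.

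The other case of the model is the hyperbolic-elliptic one, where $\varphi$ solves a Poisson equation. After the works of Soyeur \cite{Soy} and of Kenig and Nahmod \cite{KN}, it was solved for small data in the critical space by Bejenaru, Ionescu and Kenig \cite{BIK} in the integrable case, and by Zhang and Zhou \cite{ZZ} in the non integrable one. The corresponding theorem for Schr\"odinger maps is due to Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}.

Much less is known for (\ref{Ish}) with $\kappa\ne0$. The velocity (\ref{rad}) gains no derivative in one of the two directions, and it does not decay at infinity. Hayashi and Saut \cite{HS} treated small analytic data. Hayashi and Naumkin \cite{HN} obtained global solutions for small data in weighted Sobolev spaces, and Kenig, Ponce and Vega \cite{KPV} proved local well-posedness in weighted Sobolev spaces for data of any size. To our knowledge, no global result was available without weights, and no result at all near the critical regularity. Here we solve the small data problem in the critical space, for every $\kappa$.

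We start from the scheme used by Pilod \cite{Pil} for higher-order KdV-type equations. On each dyadic frequency block, the factor which carries the derivatives is placed in the smoothing space $L^\infty_xL^2_t$ and its coefficient in the maximal function space $L^1_xL^\infty_t$. The retarded smoothing estimate then closes a contraction. The maximal function norm is what forces the weights. In our problem the coefficient is $w=\int|\nabla S|^2dx_2$, and its $L^1_{x_1}L^\infty_t$ norm is not bounded by the critical norm, even for free waves.

We keep this pairing and modify it in two ways. First, $\|w\|_{L^1_xL^\infty_t}$ is replaced by the supremum of $\int w(t,\gamma(t))\,dt$ over the Lipschitz curves $\gamma$ which travel at about the speed of the wave being estimated. This quantity is in turn controlled by the smoothing norm, so that no weight is needed. Second, dyadic annuli are replaced by all dyadic intervals, with a packing condition which removes the logarithmic divergences. The main linear result is the retarded estimate in this setting (Proposition \ref{retarded}). To apply it, we write (\ref{Ish}) in a frame which is parallel in the $x_2$ direction. We then use the compatibility conditions to express every cubic term through Galilean invariant operators.

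Several ingredients are borrowed. Moving frames were applied to Schr\"odinger maps in \cite{CSU}. Smoothing estimates were applied to nonlocal terms like (\ref{rad}) by Linares and Ponce \cite{LP}, and their one-dimensional form with values in $L^2$ appears in \cite{HH}. Lemma \ref{energy} is a version of Kato's argument \cite{Kat}. Using the density of one wave as a weight for another is the idea of the interaction estimates of Planchon and Vega \cite{PV} and of Ifrim and Tataru \cite{IT}. The Whitney decomposition comes from \cite{TVV}, and the commutation in Proposition \ref{linear} is similar to an argument for disjoint pairs in $N$-body scattering \cite{IO}. We also mention Hadama's $L^2$ theory \cite{Had} for one-dimensional equations with a derivative of $|u|^2$ as potential.

Section 2 contains the notation and the statements. The linear estimates are proved in Section 3, and they are applied to a class of semilinear systems in Section 4. In Section 5 we reduce (\ref{Ish}) to such a system and prove the theorems.

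\section{Statements of the results}

\noindent\textbf{1. Notation.} We write $A\lesssim B$ if $A\le CB$ with $C$ depending at most on $\kappa$, and $\langle x\rangle=(1+x^2)^{1/2}$. The letter $J$ denotes a compact time interval. For $k\in\{1,2\}$ we set $k'=3-k$ and $\p_k^{-1}f=\int_{-\infty}^{x_k}f$. If $u,v\in H^\infty(\R^2)$, then $\p_k^{-1}(uv)$ is bounded with all its derivatives. Moreover, by the Cauchy-Schwarz inequality,
\begin{equation}\label{volt}
\|u\,\p_{k'}^{-1}(vf)\|_{L^2}\le\|u\|_{L^\infty_{x_k}L^2_{x_{k'}}}\|v\|_{L^\infty_{x_k}L^2_{x_{k'}}}\|f\|_{L^2}.
\end{equation}

Fix $Q\in\Sp^2$ and a unit vector $e\perp Q$. For $s=1$ or $s=\infty$, let
$$H^s_Q=\{S:\R^2\to\Sp^2\ :\ S-Q\in H^s\},$$
with the topology of $H^s$. By mollification and projection on the sphere, $H^\infty_Q$ is dense in $H^1_Q$ (see \cite{SU}).

Let $S\in H^1_Q$. On almost every line $x_1=\mathrm{const}$ there is a unique unit vector field $e_1\perp S$ which is parallel along $S$ and tends to $e$ as $x_2\to-\infty$ (Lemma \ref{frame} below). We set $e_2=S\times e_1$ and
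$$\Psi(S)=(\psi_1,\psi_2),\qquad \psi_j=e_1\cdot\p_jS+i\,e_2\cdot\p_jS.$$
Note that $|\Psi(S)|=|\nabla S|$.

\medskip
\noindent\textbf{2. Frequency localization.} Fix $\eta\in C_0^\infty(-1,1)$ with $0\le\eta\le1$ and $\sum_{j\in\mathbb Z}\eta(\cdot-j)=1$. A dyadic interval is an interval $I=[j\ell,(j+1)\ell]$ with $j\in\mathbb Z$ and $\ell\in2^{\mathbb Z}$. We denote its center by $c_I$ and its length by $\ell_I$. Let $P_I$ be the Fourier multiplier on $\R$ with symbol $\eta((\xi-c_I)/\ell_I)$. This symbol is supported in
$$I^*=[c_I-\ell_I,c_I+\ell_I],$$
and $\sum_{\ell_I=\ell}P_I=1$ for each $\ell$. We also fix a Schwartz function $k_0$ such that convolution with $k_0$ has the symbol $\xi$ on $[-3,3]$, and we set $M=\max(10,4\|k_0\|_{L^1})$.

\medskip
\noindent\textbf{3. Function spaces.} An \emph{$I$-curve} is a Lipschitz function $\gamma:\R\to\R$ with $|\gamma'-2c_I|\le M\ell_I$. For a continuous function $w\ge0$ on $J\times\R$, define
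$$[w]_I=\sup\Big\{\int_Jw(t,\gamma(t))\,dt\ :\ \gamma\text{ is an $I$-curve}\Big\}.$$
If $|c_I|\ge M\ell_I$, then $[w]_I\le|c_I|^{-1}\|w\|_{L^1_xL^\infty_t}$. In this sense $[w]_I$ refines the maximal function norm.

An \emph{admissible system} is a family $\w=(w_I)$ of continuous functions on $J\times\R$, finitely many of which are nonzero, such that
\begin{equation}\label{adm}
0\le w_I\le\ell_I^2\qquad\text{and}\qquad\sum_{I:\ \xi\in I^*}[w_I]_I\le1\quad\text{for all }\xi\in\R.
\end{equation}
We associate with it the operator $K_\w$ given by
$$K_\w u=(w_I^{1/2}P_Iu)_I,\qquad\|K_\w u\|^2=\sum_I\int_J\int w_I|P_Iu|^2.$$
For functions on $J\times\R^2$, we write $K^k_\w$ when it acts in the variable $x_k$. For $u\in C(J;L^2(\R^2))$ we set
$$
\|u\|_{X(J)}=\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^4_{t,x}}+\sum_{k=1}^2\Big(\|u\|_{L^6_{t,x_k}L^2_{x_{k'}}}+\sup_\w\|K^k_\w u\|\Big).
$$
For $f\in L^1(J;L^2)$, we denote by $\|f\|_{X'(J)}$ the supremum of $|\iint f\bar u|$ over the $u\in C(J;L^2)$ with $\|u\|_{X(J)}\le1$. Clearly $\|f\|_{X'}\le\|f\|_{L^1_tL^2_x}$.

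\medskip
\noindent\textbf{4. Main results.}

\begin{theo}\label{th1}
Let $\kappa\in\R$. There is $\delta>0$ such that, for every $S_0\in H^\infty_Q$ with $\|\nabla S_0\|_{L^2}<\delta$, the IVP (\ref{Ish})--(\ref{rad}) has a unique solution $S\in C(\R;H^\infty_Q)$. It satisfies
\begin{equation}\label{bound}
\sup_{t\in\R}\|\nabla S(t)\|_{L^2}+\|\nabla S\|_{L^4(\R\times\R^2)}\lesssim\|\nabla S_0\|_{L^2},
\end{equation}
and $\sup_{t\in\R}\|\nabla S(t)\|_{H^s}<\infty$ for every $s\in\mathbb N$.
\end{theo}

\begin{theo}\label{th2}
For every $T>0$, the flow map of Theorem \ref{th1} has a unique continuous extension
$$\{S_0\in H^1_Q:\|\nabla S_0\|_{L^2}<\delta\}\longrightarrow C([-T,T];H^1_Q).$$
The resulting global maps $S$ solve (\ref{Ish})--(\ref{rad}) in the sense of distributions and satisfy (\ref{bound}). Any two of them satisfy
\begin{equation}\label{lip}
\sup_{t\in\R}\|\Psi(S(t))-\Psi(\tilde S(t))\|_{L^2}\lesssim\|\Psi(S_0)-\Psi(\tilde S_0)\|_{L^2}.
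\end{equation}
Moreover, $e^{-it\Delta}\Psi(S(t))$ has limits in $L^2(\R^2)$ as $t\to\pm\infty$.
\end{theo}

\begin{rema}
For $\kappa=0$, global well-posedness is the two-dimensional theorem of \cite{BIKT}. We do not use it, and we obtain a proof of it which does not rely on the caloric gauge. Large data are not treated here, and uniqueness in Theorem \ref{th2} is asserted only among limits of smooth solutions.
\end{rema}

\section{Linear estimates}

\noindent\textbf{1. Estimates for phase localized functions on the line.} In this paragraph, functions take their values in a separable Hilbert space $\mathcal H$, with norm $|\cdot|$ and inner product $(\cdot,\cdot)$. Let $J=[t_-,t_+]$ and
$$Rf(t)=\int_{t_-}^te^{i(t-t')\p_x^2}f(t')\,dt',\qquad R^*f(t)=\int_t^{t_+}e^{i(t-t')\p_x^2}f(t')\,dt'.$$
All the constants are independent of $J$ and $\mathcal H$.

\begin{lemm}\label{time}
Let $w\ge0$ be bounded and continuous on $J\times\R$, with $[w]_I\le1$. Extend $w$ by zero, and let $w_\epsilon$ be its convolution with a nonnegative mollifier. Then there is a smooth function $b$ on $\R^2$, with bounded derivatives, such that $0\le b\le1$ and
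\begin{equation}\label{bdot}
\dot b:=\p_tb+2c_I\p_xb\ \ge\ M\ell_I|\p_xb|+w_\epsilon.
\end{equation}
\end{lemm}

\pf Let $b_0(t,x)$ be the supremum of $\int_{-\infty}^tw(t',\gamma(t'))\,dt'$ over the $I$-curves with $\gamma(t)=x$. This function is lower semicontinuous, and $0\le b_0\le1$. If $|\nu-2c_I|\le M\ell_I$, any $I$-curve can be continued with slope $\nu$. Hence
$$b_0(t+h,x+\nu h)\ge b_0(t,x)+\int_0^hw(t+r,x+\nu r)\,dr,\qquad h>0.$$
The mollification $b$ of $b_0$ therefore satisfies $\p_tb+\nu\p_xb\ge w_\epsilon$. It remains to take $\nu=2c_I\pm M\ell_I$. \qed

\begin{lemm}\label{energy}
Let $b$ be as in Lemma \ref{time}, and set $b^h(t,x)=b(t,x+h)$. Assume that $v\in C(J;L^2)$ has its spectrum in $[c_I-3\ell_I,c_I+3\ell_I]$ and that $(\p_t-i\p_x^2)v=f\in L^1_tL^2_x$. Then the quantity $E=\sup_h\iint\dot b^h|v|^2$ satisfies
\begin{equation}\label{E}
E\le2\|v\|^2_{L^\infty_tL^2_x}+4\sup_h\Big|\iint b^h(f,v)\Big|,\qquad
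\iint w_\epsilon|P_Iv|^2\lesssim E.
\end{equation}
\end{lemm}

\pf Note that $E$ is finite. We have
$$\frac d{dt}\int b^h|v|^2=\int\dot b^h|v|^2+2\Re\int\p_xb^h\,((-i\p_x-c_I)v,v)+2\Re\int b^h(f,v).$$
Here $(-i\p_x-c_I)v$ is the convolution of $v$ with a kernel of $L^1$ norm $\ell_I\|k_0\|_{L^1}$. By (\ref{bdot}) and the Cauchy-Schwarz inequality, the time integral of the second term on the right is at most $2M^{-1}\|k_0\|_{L^1}E\le E/2$ in absolute value. This gives the first estimate. The second one holds because $w_\epsilon\le\dot b$ and the kernel of $P_I$ has a bounded $L^1$ norm. \qed

\begin{prop}[Smoothing effect]\label{smooth}
For every admissible system $\w$,
\begin{equation}\label{hom}
\|K_\w e^{it\p_x^2}u_0\|\lesssim\|u_0\|_{L^2},\qquad
\|RK_\w^*F\|_{L^\infty_tL^2_x}+\|R^*K_\w^*F\|_{L^\infty_tL^2_x}\lesssim\|F\|.
\end{equation}
\end{prop}

\pf Apply Lemma \ref{energy} to $w=w_I/[w_I]_I$ and $v=P_Ie^{it\p_x^2}u_0$, and use $w_\epsilon\le\dot b$. Letting $\epsilon\to0$, Fatou's lemma gives
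$$\iint w_I|P_Ie^{it\p_x^2}u_0|^2\le2[w_I]_I\|P_Iu_0\|_{L^2}^2.$$
Summing over $I$ with Plancherel's theorem and (\ref{adm}), we get the first estimate. The second one is its dual, applied to truncations of $F$ in time. \qed

\begin{prop}[Retarded smoothing effect]\label{retarded}
For any two admissible systems $\w$ and $\w'$, we have $\|K_{\w'}RK_\w^*F\|\lesssim\|F\|$.
\end{prop}

\pf Fix a finite family $\mathcal I$ of dyadic intervals. Let $\mathcal C$ be the supremum of the norms of the operators $K_{\w'}RK_\w^*$, over the admissible systems supported in $\mathcal I$. It is finite, since $w_I\le\ell_I^2$ and $J$ is compact. By duality, it also bounds $K_{\w'}R^*K_\w^*$. We prove that $\mathcal C\lesssim(1+\mathcal C)^{1/2}$, with a constant independent of $\mathcal I$.

Write $I\prec I'$ if $\ell_I\le\ell_{I'}$ and $I^*\cap I'^*\ne\emptyset$. Set $f_I=P_I(w_I^{1/2}F_I)$, so that $K_\w^*F=\sum_If_I$.

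\smallskip
\emph{Step 1.} Fix $I'$, and let $\mathcal S\subset\mathcal I$ be any set of intervals $I\prec I'$. Put
$$f=\sum_{I\in\mathcal S}f_I,\qquad\alpha^2=\sum_{I\in\mathcal S}\|F_I\|_{L^2}^2,\qquad v=Rf\ \text{ or }\ v=R^*f.$$
We claim that, for every bounded continuous $w\ge0$,
\begin{equation}\label{claim}
\iint w|P_{I'}v|^2\lesssim(1+\mathcal C)\,[w]_{I'}\,\alpha^2.
\end{equation}
We may assume that $[w]_{I'}=1$. Let $\lambda=\ell_{I'}$. The spectrum of $v$ lies in $[c_{I'}-3\lambda,c_{I'}+3\lambda]$, and $(\p_t-i\p_x^2)v=\pm f$. Thus Lemma \ref{energy} applies, with $I'$ in place of $I$. By (\ref{hom}), $\|v\|_{L^\infty_tL^2_x}\lesssim\alpha$. For the other term in (\ref{E}), we write
$$\iint b^h(f,v)=\sum_{I\in\mathcal S}\iint w_I^{1/2}\big(F_I,\ b^hP_Iv+[P_I,b^h]v\big).$$
The terms $b^hP_Iv$ contribute at most $\alpha\|K_\w v\|\le\mathcal C\alpha^2$.

To treat the commutators, fix a length $\ell\le\lambda$. If $\ell_I=\ell$, then
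$$[P_I,b^h]v(x)=\int e^{ic_Iy}\,\ell\check\eta(\ell y)\big(b^h(x-y)-b^h(x)\big)v(x-y)\,dy.$$
Parseval's identity for the periodization of a function $G$ gives
$$\sum_{\ell_I=\ell}\Big|\int e^{ic_Iy}G(y)\,dy\Big|^2\lesssim\ell^{-1}\int\langle\ell y\rangle^2|G(y)|^2dy.$$
Therefore
$$\sum_{\ell_I=\ell}\|[P_I,b^h]v\|_{L^2_{t,x}}^2\lesssim\int\ell\langle\ell y\rangle^{-4}\Big(\iint|b^{h+y}-b^h|^2|v|^2\Big)dy.$$
Since $0\le b\le1$, (\ref{bdot}) shows that
$$|b^{h+y}-b^h|^2\le|b^{h+y}-b^h|\le\frac1{M\lambda}\Big|\int_0^y\dot b^{h+r}dr\Big|.$$
The inner integral above is thus at most $|y|E/\lambda$, and the sum is $\lesssim E/(\ell\lambda)$. As $w_I\le\ell_I^2$, the commutators contribute at most a constant times
$$\alpha\Big(\sum_{\ell\le\lambda}\ell^2\frac E{\ell\lambda}\Big)^{1/2}\lesssim\alpha E^{1/2}.$$
We have shown that $E\lesssim(1+\mathcal C)\alpha^2+\alpha E^{1/2}$. Hence $E\lesssim(1+\mathcal C)\alpha^2$, and (\ref{claim}) follows by letting $\epsilon\to0$.

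\smallskip
\emph{Step 2.} Let $f'_{I'}=P_{I'}((w'_{I'})^{1/2}F'_{I'})$. We have to estimate $\sum_{I,I'}\iint(Rf_I,f'_{I'})$, where only the terms with $I^*\cap I'^*\ne\emptyset$ can be nonzero. By (\ref{claim}) and the Cauchy-Schwarz inequality, the sum over $I\prec I'$ is bounded by a constant times
$$(1+\mathcal C)^{1/2}\|F'\|\Big(\sum_I\|F_I\|_{L^2}^2\sum_{I':\,I\prec I'}[w'_{I'}]_{I'}\Big)^{1/2}.$$
If $I\prec I'$, then $I'^*$ contains one of the two endpoints of $I^*$. By (\ref{adm}), the inner sum is at most $2$. In the remaining terms we have $I'\prec I$. We write them as $\iint(f_I,R^*f'_{I'})$ and exchange the roles of the two systems. Thus $\mathcal C\lesssim(1+\mathcal C)^{1/2}$. \qed

\noindent\textbf{2. Estimates for the free and the non homogeneous evolutions in the plane.} From now on $R$ and $R^*$ are defined with $\Delta$ in place of $\p_x^2$. We use the lemma of Christ and Kiselev \cite{CK}: if $f\mapsto\int_Jk(t,t')f(t')\,dt'$ is bounded from $L^p(J;B_1)$ to $L^q(J;B_2)$, where $B_1,B_2$ are Banach spaces and $p<q$, then so is its restriction to $t'<t$.

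\begin{prop}\label{linear}
Let $t_0\in J$ and $f\in L^1(J;L^2)$, and let $u\in C(J;L^2)$ solve $(\p_t-i\Delta)u=f$. Then
$$\|u\|_{X(J)}\lesssim\|u(t_0)\|_{L^2}+\|f\|_{X'(J)}.$$
\end{prop}

\pf The norm of $X$ is built from seminorms $\|\mathcal Ou\|_{L^q_t(B)}$, with $q\in\{2,4,6,\infty\}$, where $\mathcal O$ is the identity or one of the $K^k_\w$. The group $e^{it\p_{k'}^2}$ is unitary on $\mathcal H=L^2_{x_{k'}}$ and commutes with the operators acting in $x_k$. Hence Proposition \ref{smooth} and the Strichartz estimates $L^4_{t,x}$ in the plane and $L^6_{t,x}$ on the line (with Minkowski's inequality) give
\begin{equation}\label{free}
\|e^{it\Delta}u_0\|_X\lesssim\|u_0\|_{L^2}.
\end{equation}

Next we show that $\mathcal O'R\mathcal O^*$ is uniformly bounded for any two of these seminorms. The operator $\mathcal O'(R+R^*)\mathcal O^*$ is bounded, by (\ref{free}) and its dual. The Christ-Kiselev lemma then gives the claim, unless both exponents are equal to $2$. If $\mathcal O$ and $\mathcal O'$ act in the same variable, we use Proposition \ref{retarded}.

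There remains the case of $K^1_{\w'}R(K^2_\w)^*$, and the symmetric one. The operators $\Lambda_1(t)=K^1_{\w'}(t)e^{it\p_1^2}$ and $\Lambda_2(t)=K^2_\w(t)e^{it\p_2^2}$ act in different variables. Setting $G(t')=e^{-it'\p_1^2}F(t')$, we thus have
$$K^1_{\w'}R(K^2_\w)^*F(t)=e^{it\p_2^2}\int_{t_-}^t\Lambda_2(t')^*\,\Lambda_1(t)G(t')\,dt'.$$
For fixed $t$, the dual estimate in (\ref{hom}) bounds the square of the norm of this expression by $C\int_J\|\Lambda_1(t)G(t')\|^2dt'$. We integrate in $t$ and use the first estimate in (\ref{hom}). The result is at most $C\|F\|^2$.

By duality, $\|R^*\mathcal O^*F\|_X\lesssim\|F\|$, where $F$ is measured in the dual of $L^q_t(B)$. Pairing $f$ with $R^*\mathcal O^*F$, for $F$ in a norming set of regular functions, we obtain $\|Rf\|_X\lesssim\|f\|_{X'}$. Finally $u-Rf$ is a free solution, with $L^2$ norm at most $\|u(t_0)\|_{L^2}+\|Rf(t_0)\|_{L^2}$. \qed

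\section{Multilinear estimates and a semilinear system}

\noindent\textbf{1. The bilinear estimate.} Fix $k\in\{1,2\}$. In this paragraph and the next, we write $x=x_k$, we let $P_I$ act in this variable, and $|\cdot|$ is the norm of $L^2_{x_{k'}}$. We write $I\sim I'$ if the two intervals have the same length $\ell$ and
$$4M\ell\le|c_I-c_{I'}|\le50M\ell.$$
Define
$$\mathcal B_k(u,v)^2=\sum_{I\sim I'}\int_J\iint\frac{\ell_I^2}{\langle\ell_I(x-y)\rangle^2}\,|P_Iu(t,x)|^2\,|P_{I'}v(t,y)|^2\,dx\,dy\,dt.$$

\begin{prop}\label{bil}
We have $\mathcal B_k(u,v)\lesssim\|u\|_X\|v\|_X$.
\end{prop}

\pf Let $\|v\|_X=1$. For $I$ in an arbitrary finite family, set
$$w_I(t,x)=\sum_{I'\sim I}\int\ell_I^2\langle\ell_I(x-y)\rangle^{-2}|P_{I'}v(t,y)|^2dy.$$
It suffices to show that $(w_I)$ is admissible after division by an absolute constant. The bound $w_I\lesssim\ell_I^2$ follows from $\|v\|_{L^\infty_tL^2}\le1$.

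Fix $\xi$, and choose an $I$-curve $\gamma_I$ for each $I$ of the family with $\xi\in I^*$. Then
\begin{equation}\label{swap}
\sum_{I:\,\xi\in I^*}\int_Jw_I(t,\gamma_I(t))\,dt=\sum_{I'}\iint w'_{I'}|P_{I'}v|^2,
\end{equation}
where
$$w'_{I'}(t,y)=\sum_{I\sim I',\ \xi\in I^*}\ell_I^2\langle\ell_I(y-\gamma_I(t))\rangle^{-2}.$$
The last sum has at most three terms, so $w'_{I'}\le3\ell_{I'}^2$. If $\gamma$ is an $I'$-curve and $I\sim I'$, the derivative of $\gamma-\gamma_I$ has a constant sign and is at least $6M\ell_I$ in absolute value. Hence $[w'_{I'}]_{I'}\lesssim1$.

Moreover, if $w'_{I'}\ne0$, every point of $I'^*$ is at a distance comparable to $\ell_{I'}$ from $\xi$. These intervals $I'^*$ therefore have bounded overlap. Thus $(w'_{I'})$ is admissible up to a constant, and (\ref{swap}) is $\lesssim\|v\|_X^2=1$. \qed

\noindent\textbf{2. The trilinear estimate.} Consider the operators
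\begin{align*}
T_k(u_1,u_2,u_3)&=\p_ku_1\,\p_{k'}^{-1}(u_2\bar u_3)-u_1\,\p_{k'}^{-1}(\p_ku_2\,\bar u_3),\\
T'_k(u_1,u_2,u_3)&=u_1\,\p_k\p_{k'}^{-1}(u_2\bar u_3).
\end{align*}

\begin{prop}\label{tri}
Let $T$ be $T_k$ or $T_k'$. If $u_1,u_2,u_3\in C(J;H^\infty)$ and $u_4\in C(J;L^2)$, then
\begin{equation}\label{quad}
\Big|\iint T(u_1,u_2,u_3)\bar u_4\Big|\lesssim\mathcal B_k(u_1,u_3)\mathcal B_k(u_2,u_4)+\mathcal B_k(u_1,u_4)\mathcal B_k(u_2,u_3).
\end{equation}
In particular, $\|T(u_1,u_2,u_3)\|_{X'}\lesssim\|u_1\|_X\|u_2\|_X\|u_3\|_X$.
\end{prop}

\pf For functions of $x_{k'}$, the form $\Gamma(f_1,\dots,f_4)=\int f_1\bar f_4\,\p_{k'}^{-1}(f_2\bar f_3)$ is bounded by $\prod_j|f_j|$. Taking the Fourier transform in $x$, the integral in (\ref{quad}) is a constant multiple of
$$\int_J\int_{\xi_1+\xi_2=\xi_3+\xi_4}m\ \Gamma\big(\hat u_1(\xi_1),\dots,\hat u_4(\xi_4)\big),$$
which converges absolutely. Here $m=\xi_1-\xi_2$ for $T_k$, and $m=\xi_2-\xi_3$ for $T_k'$. On the domain of integration, put
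$$p=\xi_1-\xi_3=\xi_4-\xi_2,\qquad q=\xi_1-\xi_4=\xi_3-\xi_2.$$
Then $m=p+q$ or $m=-q$. In both cases $m$ is a linear form in $(p,q)$.

Choose a smooth $\rho$, supported where $10M\le|(p,q)|\le40M$, such that $\sum_{\ell\in2^{\mathbb Z}}\rho(p/\ell,q/\ell)=1$ away from the origin. In the term of index $\ell$, decompose each $u_j$ into the pieces $P_{I_j}u_j$ with $\ell_{I_j}=\ell$. If a quadruple $(I_1,\dots,I_4)$ contributes, its intervals are at distance $\lesssim\ell$ from each other. Moreover $|p|\ge7M\ell$ or $|q|\ge7M\ell$ at some point of the support. In the first case $I_1\sim I_3$ and $I_2\sim I_4$. In the second case $I_1\sim I_4$ and $I_2\sim I_3$.

Multiply $m\rho(p/\ell,q/\ell)$ by cutoffs at scale $\ell$ which are equal to $1$ on each $I_j^*$. The resulting symbol on $\R^4$ has a kernel bounded by $C\ell\prod_j\ell\langle\ell h_j\rangle^{-2}$. The contribution of the quadruple is therefore at most
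$$C\ell\iint U_1U_2U_3U_4\,dx\,dt,\qquad U_j(t,x)=\int\ell\langle\ell h\rangle^{-2}|P_{I_j}u_j(t,x-h)|\,dh.$$
In the first case we bound it by $C\ell\|U_1U_3\|_{L^2}\|U_2U_4\|_{L^2}$. The convolution of $\ell\langle\ell\,\cdot\rangle^{-2}$ with itself is $\lesssim\ell\langle\ell\,\cdot\rangle^{-2}$. Hence, by the Cauchy-Schwarz inequality, $\ell\|U_1U_3\|_{L^2}^2$ is bounded by a constant times the term $(I_1,I_3)$ of $\mathcal B_k(u_1,u_3)^2$. The same holds for the other pair.

Each pair of intervals belongs to a bounded number of quadruples. We can thus sum over all the quadruples, of all scales, by the Cauchy-Schwarz inequality. The second case is identical. The last assertion follows from Proposition \ref{bil}. \qed

\noindent\textbf{3. The semilinear system.} Let $\psi=(\psi_1,\psi_2)$. We say that $\mathcal N=(\mathcal N_1,\mathcal N_2)$ is a \emph{good nonlinearity} if each $\mathcal N_m(\psi)$ is a finite linear combination of terms
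$$T_k(u_1,u_2,u_3),\quad T'_k(u_1,u_2,u_3),\quad u_1u_2\bar u_3,\quad u_1\,\p_2^{-1}(u_2\bar u_3)\,\p_2^{-1}(u_4\bar u_5),$$
with $u_j\in\{\psi_1,\psi_2\}$. By H\"older's inequality, the $X'$ norms of the last two terms are at most
\begin{equation}\label{easy}
\prod_{j=1}^3\|u_j\|_{L^4_{t,x}}\qquad\text{and}\qquad\prod_{j=1}^5\|u_j\|_{L^6_{t,x_1}L^2_{x_2}}.
\end{equation}

\begin{prop}\label{semi}
Let $\mathcal N$ be a good nonlinearity. There is $\delta>0$ such that, for $\psi^{\rm in}\in H^\infty$ with $\|\psi^{\rm in}\|_{L^2}<\delta$, the problem
\begin{equation}\label{red}
(\p_t-i\Delta)\psi=\mathcal N(\psi),\qquad\psi(0)=\psi^{\rm in},
\end{equation}
has a solution $\psi\in C(\R;H^\infty)$, which is unique in $C(J;H^\infty)$ for every $J\ni0$. Uniformly in $J$, we have
\begin{equation}\label{semibd}
\|\psi\|_{X(J)}\lesssim\|\psi^{\rm in}\|_{L^2},\qquad\|\psi-\tilde\psi\|_{X(J)}\lesssim\|\psi^{\rm in}-\tilde\psi^{\rm in}\|_{L^2}.
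\end{equation}
Moreover, $\psi$ is bounded on $\R$ in every $H^s$, and $e^{-it\Delta}\psi(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{prop}

\pf The map $\mathcal N$ is continuous on $H^\infty$, so the Picard iterates $\psi^{(n)}$ belong to $C(J;H^\infty)$. By Proposition \ref{tri} and (\ref{easy}), if $\psi,\tilde\psi\in C(J;H^\infty)$ have $X$ norms at most $r\le1$, then
\begin{equation}\label{contr}
\|\mathcal N(\psi)-\mathcal N(\tilde\psi)\|_{X'}\lesssim r^2\|\psi-\tilde\psi\|_X.
\end{equation}
For small $\delta$, Proposition \ref{linear} shows that the iterates converge in $X(J)$ and that their limit satisfies (\ref{semibd}).

Let $\|\psi\|_{X^s}=\max_{|\beta|\le s}\|\p_x^\beta\psi\|_X$. The multilinear terms obey the Leibniz rule. Separating the terms where all the derivatives fall on one factor, we get for $s\ge1$
$$\|\psi^{(n+1)}\|_{X^s}\le C\|\psi^{\rm in}\|_{H^s}+C\delta^2\|\psi^{(n)}\|_{X^s}+C_s(1+\|\psi^{(n)}\|_{X^{s-1}})^5,$$
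with $C$ independent of $s$. By induction on $s$, the iterates are bounded in $X^s$, uniformly in $n$ and $J$. By interpolation they converge in $C(J;H^\infty)$, and their limit solves (\ref{red}).

Suppose that another solution $\tilde\psi\in C(J;H^\infty)$ agrees with $\psi$ at some time $t_0$. Since $\mathcal N(\tilde\psi)\in L^1_tL^2_x$, Proposition \ref{linear} gives $\|\tilde\psi\|_X\lesssim\delta$ on a short interval around $t_0$. There $\tilde\psi=\psi$, by (\ref{contr}). Uniqueness follows by connectedness.

Finally,
$$\|e^{-it_2\Delta}\psi(t_2)-e^{-it_1\Delta}\psi(t_1)\|_{L^2}\lesssim\|\mathcal N(\psi)\|_{X'([t_1,t_2])}.$$
By (\ref{quad}) and (\ref{easy}), the right side is controlled by the quantities $\mathcal B_k(\psi_i,\psi_j)$, $\|\psi\|_{L^4}$ and $\|\psi\|_{L^6_{t,x_1}L^2_{x_2}}$, taken over $[t_1,t_2]$. They are defined by time integrals which converge on $\R$, so they tend to $0$ as $t_1,t_2\to\pm\infty$. \qed

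\section{Proof of Theorems \ref{th1} and \ref{th2}}

\noindent\textbf{1. The parallel frame.}

\begin{lemm}\label{frame}
Let $\sigma:\R\to\Sp^2$ satisfy $\sigma-Q\in H^1(\R)$. There is a unique unit vector field $e_1\perp\sigma$ such that $e_1'=-(e_1\cdot\sigma')\sigma$ and $e_1(-\infty)=e$. If $\sigma^n-\sigma\to0$ in $H^1(\R)$, then $e_1^n\to e_1$ locally uniformly.
\end{lemm}

\pf On a half-line $(-\infty,y_0]$ where $|\sigma-Q|\le1/2$, let $f_1$ be the normalization of $e-(e\cdot\sigma)\sigma$, and let $f_2=\sigma\times f_1$. Then
$$f_2\cdot f_1'=-\frac{(e\cdot(\sigma-Q))\,(f_2\cdot\sigma')}{|e-(e\cdot\sigma)\sigma|}$$
is integrable. We set
\begin{equation}\label{angle}
e_1=f_1\cos\vartheta+f_2\sin\vartheta,\qquad\vartheta(y)=-\int_{-\infty}^yf_2\cdot f_1',
\end{equation}
and we continue $e_1$ to $\R$ by its linear equation. Both steps are continuous with respect to $\sigma$. Uniqueness holds because parallel transport preserves inner products. \qed

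Let $S\in C(J;H^\infty_Q)$ solve (\ref{Ish})--(\ref{rad}), and write $\p_0=\p_t$. The frame $\mathcal F=(S,e_1,e_2)\in SO(3)$ is smooth. For $\mu=0,1,2$, set
$$\psi_\mu=e_1\cdot\p_\mu S+i\,e_2\cdot\p_\mu S,\qquad A_\mu=e_2\cdot\p_\mu e_1,\qquad D_\mu=\p_\mu+iA_\mu.$$
Then $\p_\mu\mathcal F=\mathcal F\Omega_\mu$, where
$$\Omega_\mu=\begin{pmatrix}0&-\Re\psi_\mu&-\Im\psi_\mu\\ \Re\psi_\mu&0&-A_\mu\\ \Im\psi_\mu&A_\mu&0\end{pmatrix}.$$
The integrability conditions $\p_\mu\Omega_\nu-\p_\nu\Omega_\mu+[\Omega_\mu,\Omega_\nu]=0$ are equivalent to
\begin{equation}\label{flat}
D_\mu\psi_\nu=D_\nu\psi_\mu,\qquad\p_\mu A_\nu-\p_\nu A_\mu=\Im(\psi_\mu\bar\psi_\nu).
\end{equation}
By construction $A_2=0$, and (\ref{angle}) shows that $A_0$ and $A_1$ tend to $0$ as $x_2\to-\infty$. Combining this with (\ref{flat}) and (\ref{Ish}), we find
\begin{equation}\label{defs}
\begin{gathered}
\omega=\Im(\bar\psi_1\psi_2),\qquad a_k:=\p_{k'}^{-1}\omega,\qquad V:=\kappa(a_1,-a_2),\\
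A_1=a_1,\qquad A_2=0,\qquad\psi_0=\sum_{j=1}^2(iD_j+V_j)\psi_j,\qquad A_0=-\p_2^{-1}\Im(\psi_0\bar\psi_2).
\end{gathered}
\end{equation}
In particular the frame has bounded derivatives of all orders, and $\psi=\Psi(S)$ belongs to $C^1(J;H^\infty)$. The identities which do not involve time hold for any map in $H^\infty_Q$.

\medskip
\noindent\textbf{2. Reduction to a good nonlinearity.} Now let $\psi=(\psi_1,\psi_2)\in C^1(J;H^\infty)$ be arbitrary, and take (\ref{defs}) as definitions. The second identity in (\ref{flat}) then holds for $(\mu,\nu)=(1,2)$ and $(0,2)$. The failure of the other identities is measured by
$$\zeta=D_1\psi_2-D_2\psi_1,\qquad G_m=D_0\psi_m-D_m\psi_0,\qquad g=\p_tA_1-\p_1A_0-\Im(\psi_0\bar\psi_1).$$
We also set
$$\theta_k=\p_{k'}^{-1}\Re(\bar\psi_k\zeta),\qquad\Theta=(\kappa-1)\theta_1-\kappa\theta_2,$$
and $\epsilon_{12}=-\epsilon_{21}=1$, $\epsilon_{11}=\epsilon_{22}=0$. Below, the index $j$ is summed over $\{1,2\}$.

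\begin{lemm}\label{alg}
There is a good nonlinearity $\mathcal N$, depending only on $\kappa$, such that for $m=1,2$
\begin{equation}\label{id}
G_m=(\p_t-i\Delta)\psi_m-\mathcal N_m(\psi)+i\Theta\psi_m-\epsilon_{mj}(iD_j+V_j)\zeta.
\end{equation}
\end{lemm}

\pf We have $D_m\psi_j=D_j\psi_m+\epsilon_{mj}\zeta$ and $[D_m,D_j]=i\Im(\psi_m\bar\psi_j)$. Hence
$$D_m\psi_0=(iD_j+V_j)D_j\psi_m+\big(\p_mV_j-\Im(\psi_m\bar\psi_j)\big)\psi_j+\epsilon_{mj}(iD_j+V_j)\zeta.$$
Expanding the covariant derivatives gives $G_m=(\p_t-i\Delta)\psi_m-\mathcal G_m-\epsilon_{mj}(iD_j+V_j)\zeta$, where
\begin{align*}
\mathcal G_m={}&(\kappa-2)a_1\p_1\psi_m-\kappa a_2\p_2\psi_m-iA_0\psi_m\\
&+\big(i(\kappa-1)a_1^2-\p_1a_1\big)\psi_m+\big(\p_mV_j-\Im(\psi_m\bar\psi_j)\big)\psi_j.
\end{align*}
The second line is a good nonlinearity, since $\p_ka_k=\p_k\p_{k'}^{-1}\omega$ and $\p_{k'}a_k=\omega$. We have to examine the first line.

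From the definition of $\psi_0$ and from $D_1\psi_2=\p_2\psi_1+\zeta$, we get
$$\Im(\psi_0\bar\psi_2)=\p_1\Re(\psi_1\bar\psi_2)+\tfrac12\p_2(|\psi_2|^2-|\psi_1|^2)-\kappa a_1\omega-\Re(\bar\psi_1\zeta).$$
Since $2a_1\omega=\p_2a_1^2$, it follows that
\begin{equation}\label{A0}
A_0=-\p_1\p_2^{-1}\Re(\psi_1\bar\psi_2)+\tfrac12(|\psi_1|^2-|\psi_2|^2)+\tfrac\kappa2a_1^2+\theta_1.
\end{equation}

For the transport terms, put $2i\omega_k=\bar\psi_1\p_k\psi_2-\bar\psi_2\p_k\psi_1$. For any function $u$,
\begin{equation}\label{transp}
a_k\p_ku=\frac1{2i}\big(T_k(u,\psi_2,\psi_1)-T_k(u,\psi_1,\psi_2)\big)+u\,\p_{k'}^{-1}\omega_k.
\end{equation}
Using $\p_1\psi_2=\p_2\psi_1-ia_1\psi_2+\zeta$, we compute
\begin{align*}
2i\omega_1&=2\Re(\bar\psi_1\p_1\psi_2)-\p_1(\psi_1\bar\psi_2)
=\p_2(|\psi_1|^2+a_1^2)-\p_1(\psi_1\bar\psi_2)+2\Re(\bar\psi_1\zeta),\\
2i\omega_2&=\p_2(\bar\psi_1\psi_2)-2\Re(\bar\psi_2\p_2\psi_1)
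=\p_2(\bar\psi_1\psi_2)-\p_1|\psi_2|^2+2\Re(\bar\psi_2\zeta).
\end{align*}
Thus $a_k\p_k\psi_m$ is the sum of a good nonlinearity and of $-i\theta_k\psi_m$. By (\ref{A0}), $-iA_0\psi_m$ is the sum of a good nonlinearity and of $-i\theta_1\psi_m$. Altogether $\mathcal G_m=\mathcal N_m(\psi)-i\Theta\psi_m$, with $\mathcal N$ good. \qed

From now on, (\ref{red}) refers to this nonlinearity. By (\ref{flat}) and (\ref{id}), $\Psi(S)$ solves (\ref{red}) whenever $S\in C(J;H^\infty_Q)$ solves (\ref{Ish})--(\ref{rad}). The next lemma provides the converse.

\begin{lemm}\label{constraint}
Let $\psi$ be the solution given by Proposition \ref{semi}, with $\delta$ small enough. If $\zeta(0)=0$, then $\zeta$, $G_1$, $G_2$ and $g$ vanish identically.
\end{lemm}

\pf By (\ref{id}),
\begin{equation}\label{G}
G_1=i\Theta\psi_1-(iD_2+V_2)\zeta,\qquad G_2=i\Theta\psi_2+(iD_1+V_1)\zeta.
\end{equation}
The definitions and the Leibniz rule for the $D_\mu$ give
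\begin{align*}
\p_2g&=-\p_t\Im(\psi_1\bar\psi_2)+\p_1\Im(\psi_0\bar\psi_2)-\p_2\Im(\psi_0\bar\psi_1)\\
&=\Im(G_2\bar\psi_1-G_1\bar\psi_2+\psi_0\bar\zeta).
\end{align*}
The terms containing $\Theta$ cancel, and $g\to0$ as $x_2\to-\infty$. Hence
\begin{equation}\label{g}
g=\p_2^{-1}\Im\big(\bar\psi_j(iD_j+V_j)\zeta+\psi_0\bar\zeta\big).
\end{equation}

Next, commuting the covariant derivatives, we obtain
$$D_0\zeta=D_1G_2-D_2G_1+[D_1,D_2]\psi_0+[D_0,D_1]\psi_2-[D_0,D_2]\psi_1.$$
Any three complex numbers satisfy
$$\Im(\psi_1\bar\psi_2)\psi_0+\Im(\psi_0\bar\psi_1)\psi_2+\Im(\psi_2\bar\psi_0)\psi_1=0,$$
so the commutators add up to $ig\psi_2$. With (\ref{G}), this yields
\begin{equation}\label{zeta}
D_0\zeta=D_j(iD_j+V_j)\zeta+i\Theta\zeta+i(\psi_2\p_1\Theta-\psi_1\p_2\Theta)+ig\psi_2.
\end{equation}

Call a term harmless if its $L^2$ norm is at most $C_\psi\|\zeta(t)\|_{L^2}$, where $C_\psi$ depends on Sobolev norms of $\psi$. The product of $\zeta$ with a bounded function is harmless. By (\ref{volt}), so are the nonlocal terms in which $\zeta$ is not differentiated. In (\ref{g}), we integrate by parts the term $\p_2^{-1}(\bar\psi_2\p_2\zeta)$, and we write
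$$\p_2^{-1}\Re(\bar\psi_1\p_1\zeta)=\p_1\theta_1-\p_2^{-1}\Re(\zeta\,\p_1\bar\psi_1).$$
We also note that $\p_{k'}\theta_k=\Re(\bar\psi_k\zeta)$. Then (\ref{zeta}) shows that, up to harmless terms, $(\p_t-i\Delta)\zeta$ is a linear combination of the $a_k\p_k\zeta$ and $\psi_{k'}\p_k\theta_k$, $k=1,2$. In view of (\ref{transp}), these are, again up to harmless terms, combinations of operators $T_k$ and $T'_k$ applied to $\zeta$ and to two components of $\psi$.

Since $\zeta\in C^1(\R;H^\infty)$, its $X$ norm is finite on compact intervals. Propositions \ref{linear} and \ref{tri} now give, for $T>0$,
$$\|\zeta\|_{X([0,T])}\le C\delta^2\|\zeta\|_{X([0,T])}+C_\psi\int_0^T\|\zeta(t)\|_{L^2}dt,$$
and likewise on $[-T,0]$. For small $\delta$, Gronwall's lemma implies that $\zeta=0$. The other quantities vanish by (\ref{G}) and (\ref{g}). \qed

\noindent\textbf{3. The map $\Psi$ on $H^1_Q$.}

\begin{lemm}\label{psi}
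The map $\Psi:H^1_Q\to L^2$ is continuous and injective. Moreover, if $S^n\in H^1_Q$, $S^n-S\to0$ in $L^2$ and $\Psi(S^n)\to\psi$ in $L^2$, then $S^n\to S$ in $H^1_Q$ and $\psi=\Psi(S)$.
\end{lemm}

\pf For the two convergence statements, we may pass to subsequences. If $S^n\to S$ in $H^1_Q$, we can assume that the convergence holds in $H^1(\R)$ on almost every line $x_1=\mathrm{const}$. The frames then converge almost everywhere by Lemma \ref{frame}, and $\Psi(S^n)\to\Psi(S)$ by dominated convergence.

If $\Psi(S)=\Psi(\tilde S)$, the two frames solve the same equation $\p_2\mathcal F=\mathcal F\Omega_2$ on almost every line. Thus $\tilde{\mathcal F}\mathcal F^{-1}$ is constant there. It tends to the identity at $-\infty$, so $S=\tilde S$.

In the last statement, $\nabla S^n$ is bounded in $L^2$, so $S\in H^1_Q$. We can assume that $S^n-S\to0$ and $\psi_2^n\to\psi_2$ in $L^2(\R)$ on almost every line. On such a line the frames are equicontinuous, and we have
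\begin{equation}\label{grad}
\p_jS^n=e^n_1\Re\psi^n_j+e^n_2\Im\psi^n_j.
\end{equation}
By Ascoli's theorem and dominated convergence, $\p_2S^n$ is relatively compact in $L^2(\R)$. Hence $S^n-S\to0$ in $H^1(\R)$ on the line. By Lemma \ref{frame}, the frames converge almost everywhere to the frame of $S$, and we can pass to the limit in (\ref{grad}) in $L^2(\R^2)$. \qed

\noindent\textbf{Proof of Theorem \ref{th1}.} The datum $\psi^{\rm in}=\Psi(S_0)$ belongs to $H^\infty$, its $L^2$ norm is less than $\delta$, and it satisfies $\zeta=0$. Let $\psi$ be the global solution of (\ref{red}). By Lemma \ref{constraint}, the fields defined by (\ref{defs}) satisfy all the identities (\ref{flat}).

For each $x$, we solve $\p_t\mathcal F=\mathcal F\Omega_0$ in $SO(3)$, starting from the frame of $S_0$. The matrices $Y_j=\p_j\mathcal F-\mathcal F\Omega_j$ vanish at $t=0$, and (\ref{flat}) gives $\p_tY_j=Y_j\Omega_0$. Hence $\p_j\mathcal F=\mathcal F\Omega_j$ for all times.

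Let $S$ be the first column of $\mathcal F$. In this frame, $\p_\mu S$ has the coordinate $\psi_\mu$ and $S\times\Delta S$ has the coordinate $iD_j\psi_j$. The formula for $\psi_0$ in (\ref{defs}) therefore says that $S$ solves (\ref{Ish})--(\ref{rad}). The derivatives of $\mathcal F$ are bounded and $\psi_0\in C(\R;H^\infty)$, so $S\in C(\R;H^\infty_Q)$.

If $\tilde S\in C(J;H^\infty_Q)$ is any solution with the same datum, then $\Psi(\tilde S)$ solves (\ref{red}), and so it is equal to $\psi$. In particular $\Psi(S)=\psi$, and $\tilde S=S$ by Lemma \ref{psi}.

The estimate (\ref{bound}) follows from (\ref{semibd}), since $|\nabla S|=|\psi|$. Finally, $\psi$ is bounded on $\R$ in every $H^s$. The equations $\p_j\mathcal F=\mathcal F\Omega_j$ then bound all the spatial derivatives of $\mathcal F$ uniformly in time, and the $H^s$ bounds for $\nabla S$ follow. \qed

\noindent\textbf{Proof of Theorem \ref{th2}.} Let $S_0^n\in H^\infty_Q$ converge to $S_0$ in $H^1_Q$, with $\|\nabla S_0^n\|_{L^2}<\delta$, and let $S^n$ be the corresponding solutions. By Lemma \ref{psi} and (\ref{semibd}), $\psi^n=\Psi(S^n)$ converges in $X(J)$, uniformly in $J$. The limit $\psi$ depends only on $S_0$. Since
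\begin{equation}\label{aL3}
\|a_k\|_{L^3_{t,x_k}L^\infty_{x_{k'}}}\le\|\psi\|^2_{L^6_{t,x_k}L^2_{x_{k'}}},
\end{equation}
with the analogous bound for differences, each product $V_k^n\psi_k^n$ converges in $L^2(\R\times\R^2)$.

We claim that the set $\{S^n(t)-Q:\ n\in\mathbb N,\ |t|\le T\}$ is relatively compact in $L^2$. Let $\chi$ be a bounded Lipschitz function on $\R^2$. Since
$$(S-Q)\cdot(S\times\Delta S)=\p_j\big((S-Q)\cdot(S\times\p_jS)\big),$$
the equation gives, for $|t|\le T$,
$$\|\chi(S^n(t)-Q)\|_{L^2}\le\|\chi(S_0^n-Q)\|_{L^2}+CT\|\nabla\chi\|_{L^\infty}+(2T)^{1/2}\sum_k\|\chi V_k^n\psi_k^n\|_{L^2_{t,x}}.$$
Taking $\chi=1$, we see that the set is bounded in $H^1$. Taking for $\chi$ a cutoff to the region $|x|\ge r$, with $|\nabla\chi|\lesssim1/r$, we see that its $L^2$ tails tend to $0$ uniformly as $r\to\infty$. The claim follows from Rellich's theorem.

Let $t_n\to t$. By the claim and Lemma \ref{psi}, every subsequence of $S^n(t_n)$ has a further subsequence which converges in $H^1_Q$. Its limit is the unique map $S(t)\in H^1_Q$ with $\Psi(S(t))=\psi(t)$. It follows that $S\in C(\R;H^1_Q)$ and that $S^n\to S$ in $C([-T,T];H^1_Q)$. As this holds for every approximating sequence, the extension of the flow map is continuous. It is unique by density.

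Writing $S\times\Delta S=\p_j(S\times\p_jS)$ and using (\ref{aL3}), we can pass to the limit in (\ref{Ish})--(\ref{rad}) in the sense of distributions. The bounds (\ref{bound}) and (\ref{lip}) follow from (\ref{semibd}). Finally, $\psi^n\to\psi$ in $L^2$ uniformly on $\R$, and each $e^{-it\Delta}\psi^n(t)$ has limits as $t\to\pm\infty$. The same is therefore true of $e^{-it\Delta}\psi(t)$. \qed

\end{document}
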